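# Optimal error estimates for superdiffusion in self-similar random incompressible flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Brownian particle in $\mathbb R^d$, $d\ge2$, carried by a random incompressible flow whose stream matrix is self-similar with a small Hurst exponent $\gamma>0$. Armstrong, Bou-Rabee and Kuusi proved that its quenched mean square displacement follows an explicit superdiffusive law up to a relative error $\gamma^{1/2}|\log\gamma|^{9/2}$, and they expected the power $\gamma^{1/2}$ to be sharp. We show that the true order of the error is $\gamma$. Under the same assumptions, its $L^p$ norm is at most $Cp\gamma$ for $p\le(C\gamma)^{-1}$, uniformly in time and in the molecular diffusivity. In the superdiffusive regime, no deterministic formula is more accurate than order $\gamma$. For Gaussian fields the factor $p$ is optimal as well. The gain comes from an expansion of the quenched law whose first-order term vanishes on radial observables. We obtain the expansion from an exact flow equation for the resolvent.

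## 1. Introduction

### 1.1. A particle in a self-similar incompressible flow

Let $X_t$ be the diffusion in $\mathbb R^d$, $d\geq 2$, with generator
$$L=\nabla\cdot(\nu I+k)\nabla=\nu\Delta+b\cdot\nabla,\qquad b=\nabla\cdot k .$$
Here $\nu>0$, and $k$ is a random antisymmetric matrix field with Hurst exponent $\gamma>0$. We write $\mathbf E^x$ for the expectation over trajectories from $x$ in a fixed environment. Expectation and $L^p$ norms over the environment are denoted by $\mathbb E$ and $\|\cdot\|_p$.

Renormalization group arguments [HK88, BG90] predict that $\mathbf E^0|X_t|^2$ grows like $t^{2/(2-\gamma)}$. For small $\gamma$, this was proved by Armstrong, Bou-Rabee and Kuusi [ABK26]. With $c_*$ the disorder strength defined in Section 1.4, set
$$R(t)=\big((\nu t)^{2-\gamma}+c_*\gamma^{-1}t^2\big)^{\frac1{2(2-\gamma)}},\qquad \nu_{\rm eff}(r)=\big(\nu^2+c_*\gamma^{-1}r^{2\gamma}\big)^{1/2}.$$
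The length $R(t)$ becomes superdiffusive after the time $t_*=(c_*^{-1}\gamma\nu^{2-\gamma})^{1/\gamma}$. The main theorem of [ABK26] states that, for $1\le p\le C^{-1}\gamma^{-1}|\log\gamma|^{-6}$,
$$\begin{aligned}
\big\|\mathbf E^0|X_t|^2-2dR(t)^2\big\|_p&\le C\big(p^{1/2}+|\log\gamma|^{1/2}\big)\gamma^{1/2}|\log\gamma|^4R(t)^2,\\
\big\|\,|\mathbf E^0X_t|^2\big\|_p&\le C\big(p+|\log\gamma|\big)\gamma|\log\gamma|^7R(t)^2 .
\end{aligned}\tag{1.1}$$
Its authors expected both powers of $\gamma$ to be sharp, because each scale of the field perturbs the effective operator by a relative amount $\gamma^{1/2}$.

### 1.2. The optimal error in the superdiffusive law

Our main result doubles the power of $\gamma$ in the first line of (1.1). It also removes all the logarithms, including the one in the range of $p$. We assume throughout the hypotheses of [ABK26], which are recalled in Section 1.4.

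**Theorem A (Superdiffusivity with optimal error).** *There exists $C(d,c_*)<\infty$ such that, if $\gamma\le C^{-1}$, then for all $\nu,t>0$ and $p\in[1,(C\gamma)^{-1}]$,*
$$\big\|\mathbf E^0|X_t|^2-2dR(t)^2\big\|_p+\big\|\,|\mathbf E^0X_t|^2\big\|_p\le Cp\gamma\,R(t)^2 .\tag{1.2}$$

The quenched variance therefore obeys the same estimate as the second moment. By Markov's inequality, a relative error larger than $\delta\in(0,1]$ has probability at most $C\exp(-\delta/(C\gamma))$.

Neither term of (1.2) can be improved, even if $2dR(t)^2$ is replaced by another deterministic quantity.

**Theorem B (Optimality).** *There exists $c(d,c_*)>0$ such that, if $\gamma\le c$, then for all $\nu>0$ and $t\ge t_*$ the bounds*
$$\inf_{a\in\mathbb R}\big\|\mathbf E^0|X_t|^2-a\big\|_p\ge cp\gamma R(t)^2,\qquad\big\|\,|\mathbf E^0X_t|^2\big\|_p\ge cp\gamma R(t)^2\tag{1.3}$$
*hold for $p=1$. If the shells of $k$ are Gaussian, they hold for every $p\in[1,c\gamma^{-1}]$.*

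Like (1.1), these results require $\gamma$ to be small. We do not treat the nonperturbative regime.

### 1.3. Expansion of the quenched law

Let $q_\sigma$ be the kernel of $e^{\sigma\Delta}$, let $\langle x\rangle=1+|x|$, and define
$$|f|_N=\sup_x\langle x\rangle^{-N}|f(x)|,\qquad|f|_{\beta,N}=\sup_x\langle x\rangle^{-N}\|f\|_{C^{\beta}(B_1(x))}.$$

**Theorem C (First-order expansion).** *Let $\beta\in(0,1)$ and $N\in\mathbb N$. There exists $C(d,c_*,\beta,N)<\infty$ such that the following holds if $\gamma\le C^{-1}$. For all $\nu,t>0$ there is a deterministic length $r_t$, with $|r_t/R(t)-1|\le C\gamma$, for which*
$$\Big\|\sup_{|f|_{\beta,N}\le1}\Big|\mathbf E^0f(X_t/r_t)-\int q_1f-\mathcal L_t(f)\Big|\,\Big\|_p\le Cp\gamma,\qquad p\in[1,(C\gamma)^{-1}].$$
*Here*
$$\mathcal L_t(f)=-\frac t{r_t^2}\int_0^1\!\!\int\nabla q_\sigma(x)\cdot\big(k(r_tx)-k(0)\big)\nabla(q_{1-\sigma}*f)(x)\,dx\,d\sigma ,\tag{1.4}$$
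*and the supremum of $|\mathcal L_t(f)|$ over the same functions has $L^p$ norm at most $C(p\gamma)^{1/2}$.*

If $f$ is radial, both gradients in (1.4) are parallel to $x$, so the integrand vanishes by antisymmetry. The fluctuations of order $\gamma^{1/2}$ thus do not affect the law of $|X_t|$. This cancellation is not available for $f(x)=(e\cdot x)^2$. The proof of (1.1) adds up estimates for such functions, and so it cannot detect the gain.

### 1.4. The assumptions

We have $k=\sum_{n\in\mathbb Z}j_n$, modulo constants. The *shells* $j_n$ are independent antisymmetric matrix fields, and $j_n$ has the law of $3^{\gamma n}j_0(3^{-n}\cdot)$. We put $b_n=\nabla\cdot j_n$ and $\square_m=(-\frac123^m,\frac123^m)^d$.

* **(J1)** $j_0$ is stationary and centered, with range of dependence $\sqrt d$.
* **(J2)** $j_0\in C^{1,1}_{\rm loc}$, and $\mathbb P\big[\sum_{i=0}^2d^{i/2}\|\nabla^ij_0\|_{L^\infty(\square_0)}>u\big]\le e^{-u^2}$ for $u\ge1$.
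* **(J3)** The law of $(j_n)$ is invariant under negation, and under $j_n\mapsto O^tj_n(O\,\cdot)O$ for signed permutation matrices $O$.
* **(J4)** $\mathbb E|\nabla\Delta^{-1}\nabla\cdot(j_0e)(0)|^2=c_*\log3$ for all unit vectors $e$, with $c_*>0$.

### 1.5. Outline of the proofs

We compare the resolvent of $L$ with the resolvent of the Laplacian having the same annealed second moment. In Section 2 we deduce from the elliptic estimates of [ABK26] that their difference is bounded by a small power of $p\gamma$.

As the spectral parameter varies, this difference satisfies an exact differential equation with a quadratic right side (Lemma 4.1). Incompressibility allows us to extract a gradient on each side of the quadratic term. The contribution of a small scale then acts as a random diffusivity, whose fluctuations average out at a geometric rate (Section 3). Summing over scales therefore costs no logarithm.

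In Section 4 we iterate this argument to expand the resolvent to second order. A parity argument then determines the running diffusivity up to a relative error $O(\gamma)$. In Section 5 we pass to fixed times and prove the theorems.

### 1.6. Relation to previous works

Annealed superdiffusive bounds for $\gamma>0$ were proved in [KO02]. The marginal case $\gamma=0$ was treated in [TV12, CHT22, CMOW22] and, in the quenched sense, in [ABK24]. An approximate differential equation for the squared diffusivity is central to [CMOW22, ABK24, ABK26]. Our equation (4.7) is a more accurate version of it.

Our argument uses the renormalization theory of [ABK26] as an input. What we take from it is stated in Proposition 2.1. The closest later work known to us is that of Armstrong and Zahedi [AZ26], who compute the structure function exponents of this model to leading order. They also work with the logarithm-free form of the coarse-graining estimate, and they compare Dirichlet solutions with their linear response, with a nonlinear part of size $\gamma(p+p^{1/2}|\log\gamma|^4)$. Their theorems concern steady scalars rather than the displacement, and they use the effective diffusivity with the relative error $\gamma^{1/2}|\log\gamma|$ of [ABK26].

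Lemma 4.1 is a flow equation in the spirit of Polchinski [Pol84]. See [ES13] for such equations in shear flows and [Duc21] for singular stochastic PDEs. The contraction of disorder by spatial averaging is familiar from [BK91]. The first identity in (5.2) is a form of the one behind the Trotter–Kato theorem [Paz83, Chapter 3].

### 1.7. Notation

We write
$$\varepsilon=(p\gamma)^{1/2},\qquad V=\nabla\cdot k\nabla,\qquad G=(1-\Delta)^{-1}.$$
An estimate involving $p$ and a constant $C$ is asserted for $1\le p\le(C\gamma)^{-1}$. In proofs we may therefore assume that $p$ is large and $\gamma$ is small, and we may use Hölder's inequality finitely many times. The notation $Y=O_p(M)$ means $\|Y\|_p\le CM$.

The letter $\eta$ denotes an arbitrarily small positive exponent. Constants depend on $d,c_*$ and on the exponents $N,\beta,\eta$ in use. The letter $\alpha\in(0,1]$ denotes an exponent which depends only on $d$ and may decrease from line to line.

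Let $Z=d^{-1}\mathbb Z^d$, and let $(\varphi_z)_{z\in Z}$ be a smooth partition of unity by translates, with $\varphi_z$ supported in $B_{1/2}(z)$. Bounding a supremum by a sum of $p$th powers gives
$$\Big\|\sup_{z\in Z}\langle z\rangle^{-\eta}|Y_z|\Big\|_p\le C\sup_{z\in Z}\|Y_z\|_p\qquad\text{for }p\ge(d+1)/\eta .\tag{1.5}$$
We also use the norm
$$\|\psi\|_*=\|\psi\|_{L^1}+\sup_{|h|\le1}|h|^{-1/2}\|\psi(\cdot+h)-\psi\|_{L^1}.$$
The kernel of $G$ satisfies $\|\nabla(\varphi_zG(x-\cdot))\|_*\le Ce^{-|x-z|/2}$.

## 2. Preliminary estimates on the resolvent

### 2.1. Units, kernels and couplings

Let $r>0$ and $\frac12\le s/\nu_{\rm eff}(r)\le2$. Working *in the units $(r,s)$* means dividing lengths by $r$ and times by $r^2/s$. The coefficient becomes $s^{-1}(\nu I+k(r\,\cdot))$, and we keep the symbols $\nu,k,j_n,L$ for the rescaled objects. The shell $j_n$ then has scale $\ell_n=3^n/r$. By (J2), for $i=0,1,2$,
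$$\|\nabla^ij_n\|_{L^\infty(B_{\ell_n}(x))}=O_p\big(p^{1/2}g\,\ell_n^{\gamma-i}\big),\qquad g=g(r):=\frac{r^\gamma}{\nu_{\rm eff}(r)}\le C\gamma^{1/2}.\tag{2.1}$$

A *kernel* is a family of signed measures $A(x,dy)$ which depends on the environment covariantly under translations. We identify it with the operator it defines, and set
$$[A]_{r,N}(z)=\sup_{x\in B_r(z)}\int\Big\langle\frac{y-x}r\Big\rangle^N|A|(x,dy).$$
We omit $r$ if $r=1$ and $z$ if $z=0$. Let $[A]_N^*=\sup_z\langle z\rangle^{-1}[A]_N(z)$. Then, for $p\ge d+1$,
$$|Af|_{N+1}\le C[A]_N^*|f|_N,\qquad\|[A]^*_N\|_p\le C\|[A]_N\|_p .\tag{2.2}$$

A *$\rho$-coupling* is a pair of environments $(j_n),(j_n')$, each of law $\mathbb P$, such that $j_n=j_n'$ in $B_\rho$ whenever $\ell_n\le\rho$. Objects computed from the second environment carry a prime.

### 2.2. Local elliptic estimates

We use the numbering of the version of [ABK26] dated September 6, 2026. By Proposition 3.1 there, its effective diffusivities $\bar s_m$ satisfy
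$$|\bar s_m/\nu_{\rm eff}(3^m)-1|\le C\gamma^{1/2}|\log\gamma| .\tag{2.3}$$
We write $(f)_Q$ for the average of $f$ over $Q$.

**Proposition 2.1 ([ABK26]).** *Work in the units $(3^m,\bar s_m)$. Let $\square$ be the unit cube and*
$$a=\nu I+\sum_{n\le m}j_n+\sum_{n>m}\big(j_n-(j_n)_\square\big).$$
*There are random variables $\mathcal E=O_p(\varepsilon)$ and $\mathcal X=O_p(1)$ with the following property. Let $u\in H^1(\square)$ solve $-Lu=\nabla\cdot\mathbf g$, and let $Q\subset\square$ be a triadic cube of side $\ell$. Put $[\mathbf g]=[\mathbf g]_{C^{1/2}(\square)}$, $e_Q=(\nu|\nabla u|^2)_Q^{1/2}$ and $\mathcal E_Q=\ell^{-1/16}\mathcal E$. Then*
$$\begin{aligned}
|(\nabla u)_Q|&\le C(1+\mathcal E_Q)e_Q+C(1+\mathcal E_Q)^2\ell^{1/2}[\mathbf g],\\
|((a-I)\nabla u)_Q|&\le C\mathcal E_Qe_Q+C(1+\mathcal E_Q)^2\ell^{1/2}[\mathbf g].
\end{aligned}\tag{2.4}$$
*Moreover,*
$$e_Q\le\mathcal X\ell^{-1/16}H,\tag{2.5}$$
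*where $H=\|u\|_{L^\infty(\square)}+[\mathbf g]$ if $Q\subset\frac1{27}\square$. If $u\in H_0^1(\square)$, then (2.5) holds for every $Q$ with $H=[\mathbf g]$.*

Here $\mathcal E$ is the quantity $\mathcal E_{1/16,\infty,2}$ of [ABK26]. Its moments are given by Lemma 4.14 there, with $n=m$. That bound is uniform in the infrared cutoff, which can be removed because the coefficients converge uniformly on $\square$. The inequalities (2.4) are Lemmas 2.11 and 2.13, applied in $Q$ with exponent $1/8$, with the ellipticity constants bounded by Lemma 2.6.

The bound (2.5) is [ABK26, Theorem C] with Hölder exponent $15/16$. In the interior case it is applied in $\frac19\square$ after the Caccioppoli inequality of Lemma 2.12. The interior estimate does not involve the boundary data, so it extends to all $H^1$ solutions by density. In the Dirichlet case it is combined with the energy bound of Lemma 2.11. Cubes larger than the minimal scale are handled by subdivision. One can take $\mathcal X=C(1+\mathcal E)^C3^{X_m+X_{m-2}}$, where $X_m$ is the minimal scale of that theorem and satisfies $\mathbb P[X_m\ge n]\le Ce^{-(n-C)/(C\gamma)}$.

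**Lemma 2.2.** *Work in the units $(r,\nu_{\rm eff}(r))$. For each $z$ there are random variables $\mathcal X_z=O_p(1)$ and $\mathcal E_z=O_p(\varepsilon^{3/4})$, and a representative $a_z$ of $\nu I+k$, with the following properties. The constant matrix $a_z-a_0$ is $O_p(\langle z\rangle^\eta)$. If $|u|+|Lu|\le1$ in $B_{C_0}(z)$, where $C_0=C_0(d)$, then*
$$[u]_{C^{1/2}(B_1(z))}\le\mathcal X_z,\qquad\Big|\int\psi\cdot(a_z-I)\nabla u\Big|\le\mathcal E_z\|\psi\|_*\tag{2.6}$$
*for bounded $\psi$ supported in $B_1(z)$.*

*Also, let $\square$ be one of the rescaled cubes $\square_m$, with side $\sigma\ge1$. There is $\mathcal X_\square=O_p(1)$ such that every solution $w\in H_0^1(\square)$ of $-Lw=\nabla\cdot\mathbf g$ satisfies*
$$\|w\|_{L^\infty}\le\mathcal X_\square\,\sigma^{3/2}[\mathbf g]_{C^{1/2}(\square)}.\tag{2.7}$$

*Proof.* In the setting of Proposition 2.1, let $F=(a-I)\nabla u$. By (2.4) and (2.5), for some $\mathcal X'=O_p(1)$,
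$$|(\nabla u)_Q|\le\mathcal X'H\ell^{-1/8},\qquad|(F)_Q|\le\mathcal X'H\ell^{-1/8}(\mathcal E+\ell^{1/2}).$$
Apply the second bound to the subcubes of $Q$ of side comparable to $\ell\min(1,\mathcal E)^2$, and average. This improves it to
$$|(F)_Q|\le C\mathcal X'H\ell^{-1/8}(\mathcal E+\mathcal E^{3/4}).$$

Let $\psi_i$ be the average of $\psi$ over the triadic cubes of side $3^{-i}$. Then $\|\psi_i-\psi_{i-1}\|_{L^1}\le C3^{-i/2}\|\psi\|_*$. Summing over $i$ gives
$$\Big|\int\psi\cdot\nabla u\Big|\le C\mathcal X'H\|\psi\|_*,\qquad\Big|\int\psi\cdot F\Big|\le C\mathcal X'H(\mathcal E+\mathcal E^{3/4})\|\psi\|_* .$$
The first inequality bounds every mollification of $\nabla u$ at scale $\delta$ by $C\mathcal X'H\delta^{-1/2}$, and hence bounds $[u]_{C^{1/2}}$. In the Dirichlet case we extend $u$ by zero, and (2.7) follows by scaling.

For (2.6) with $z=0$, take the smallest $m$ with $\square_{m-3}\supset B_{3r}$ in the original units. A bounded right side is the divergence of a $C^{1/2}$ field of comparable norm. Replacing $\bar s_m$ by $\nu_{\rm eff}(r)$ costs $C\gamma^{1/2}|\log\gamma|\le C\varepsilon^{3/4}$, by (2.3). The other points $z$ follow by stationarity. Finally, (2.1) gives
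$$\|a_z-a_0\|_p\le C\sum_{\ell_n\ge1}\ell_n^\gamma\min(1,|z|/\ell_n)\le C\langle z\rangle^\eta .\qquad\blacksquare$$

### 2.3. Tails and locality of the resolvent

Let $\tau(U)$ be the exit time from $U$.

**Lemma 2.3.** *In the units $(r,\nu_{\rm eff}(r))$, for all $N$ and $\rho\ge1$,*
$$\sup_{x\in B_1}\mathbf E^xe^{-\tau(B_\rho)}=O_p(\rho^{-N}).$$

*Proof.* The function $u(x)=\mathbf E^xe^{-\tau(B_\rho)}$ satisfies $Lu=u$ and $0\le u\le1$ in $B_\rho$. Set
$$S(\sigma)=\sum_{z\in Z\cap B_\sigma}\sup_{B_{1/2}(z)}u,\qquad\mathcal Y=1+\max_{z\in Z\cap B_\rho}\big(\mathcal X_z+\mathcal E_z+|a_z-a_0|\big).$$
By (1.5), $\mathcal Y=O_p(\rho^{1/(8d)})$.

Let $C_0+3\le\sigma\le\rho/4$ and $\theta\le\frac12$. The Hölder bound in (2.6) gives
$$S(\sigma)\le C\theta^{-d}\int_{B_{\sigma+1}}u+C\mathcal Y\theta^{1/2}S(3\sigma).$$
Let $\zeta$ be a smooth cutoff between $B_{\sigma+1}$ and $B_{2\sigma}$. Then
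$$\int\zeta u=-\sum_z\int\varphi_z\nabla\zeta\cdot a_0\nabla u\le C\mathcal Y\sigma^{-1}S(3\sigma).$$
Here we wrote $a_0=(a_z-I)+(I+a_0-a_z)$, used (2.6) for the first part, and integrated by parts in the second, which is constant.

The choice $\theta=\frac12\sigma^{-1/(2d)}$ yields $S(\sigma)\le C\mathcal Y\sigma^{-1/(4d)}S(3\sigma)$. We may assume that $\rho$ is large. Iterating $J$ times from $\sigma=3^{-J-1}\rho$, we obtain
$$\sup_{B_1}u\le C_J\big(\mathcal Y\rho^{-1/(4d)}\big)^J\rho^d .$$
Take $J=8d(N+d)$. ∎

Let $K_\lambda=\lambda(\lambda-L)^{-1}$, the law of the process at an independent exponential time of rate $\lambda$. By the lemma it is a Markov kernel and, in the same units,
$$[K_1]_N=O_p(1),\qquad\sup_{\sigma\le1}\mathbf E^0\langle X_\sigma\rangle^N=O_p(1).\tag{2.8}$$
It is the increasing limit of Dirichlet resolvents, so its adjoint is $K_\lambda(-k)$. In particular it preserves Lebesgue measure.

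**Proposition 2.4.** *In the units $(r,\nu_{\rm eff}(r))$, for every $N$ and every $\rho$-coupling with $\rho\ge1$,*
$$\sup_{|f|_N\le1}|K_1f|_{1/2,N+2}=O_p(1),\qquad[K_1-G]_N=O_p(\varepsilon^{3/4}),\qquad[K_1-K_1']_0=O_p(\rho^{-1/4}).\tag{2.9}$$

*Proof.* Let $|f|_N\le1$ and $u=K_1f$, so that $Lu=u-f$. The first bound follows from (2.2), (2.8), (2.6) and (1.5). Since $(1-\Delta)(u-Gf)=(L-\Delta)u$, we have, as distributions in $x$,
$$u(x)-Gf(x)=-\sum_z\int\nabla\big(\varphi_zG(x-\cdot)\big)\cdot(a_z-I)\nabla u .$$
Mollify in $x$ and apply (2.6). For $x\in B_1$ this bounds the left side by $C[K_1]_N^*\sum_ze^{-|z|/2}\langle z\rangle^{N+1}\mathcal E_z$, which gives the second bound.

For the third, let $|f|\le1$, $u'=K_1'f$ and $w=u-u'$. We may assume that $\rho$ is large. Take a cube $\square$ as in (2.7) with side $\sigma\asymp\rho^{1/8}$. In $\square$,
$$(1-L)w=\nabla\cdot(\tilde b\,u'),\qquad\tilde b=\sum_{\ell_n>\rho}(b_n-b_n').$$
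We have $\|\tilde b\|_{C^{1/2}(\square)}=O_p(\rho^{\gamma-1})$. By (2.6), $\|u'\|_{C^{1/2}(\square)}=O_p(\sigma)$, uniformly in $f$.

Let $w_0\in H^1_0(\square)$ solve $-Lw_0=\nabla\cdot(\tilde bu')$. By (2.7), $\|w_0\|_{L^\infty}=O_p(\sigma^{5/2}\rho^{\gamma-1})$, which is $O_p(\rho^{-1/4})$. Since $(1-L)(w-w_0)=-w_0$ and $|w|\le2$, the maximum principle gives
$$|w(x)|\le2\|w_0\|_{L^\infty}+2\mathbf E^xe^{-\tau(\square)} .$$
We conclude by Lemma 2.3. ∎

### 2.4. The annealed diffusivity

Define
$$s(\lambda)=\frac\lambda{2d}\,\mathbb E\int|y|^2K_\lambda(0,dy),\qquad r(\lambda)=\Big(\frac{s(\lambda)}\lambda\Big)^{1/2}.$$
We call $(r(\lambda),s(\lambda))$ the *natural units at $\lambda$*. In these units $\lambda=1$ and $s(1)=1$. By (J3), the measures $\mathbb EK_1(0,\cdot)$ and $G(0,\cdot)$ then have the same moments of order at most two.

Let $\tilde r$ solve $\lambda=\nu_{\rm eff}(\tilde r)/\tilde r^2$. By (2.9), both $s(\lambda)/\nu_{\rm eff}(\tilde r)$ and $r(\lambda)/\tilde r$ equal $1+O(\gamma^{3/8})$. A dilation by such a factor changes $G$ by $O(\gamma^{3/8})$ in each seminorm $[\cdot]_N$. Hence $\frac12\le s(\lambda)/\nu_{\rm eff}(r(\lambda))\le2$, and (2.1), (2.8) and (2.9) hold in natural units.

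**Lemma 2.5.** *Let $\chi(k)=\int y\,K_\lambda(0,dy)$. In the original units,*
$$s'(\lambda)=\frac1d\,\mathbb E[\chi(k)\cdot\chi(-k)],\qquad0\le s(\lambda)-\nu\le\frac{Cr(\lambda)^{2\gamma}}{\gamma\nu}.\tag{2.10}$$

*Proof.* Consider the stationary fields
$$\chi(x)=\int(y-x)K_\lambda(x,dy),\qquad\omega(x)=\int|y-x|^2K_\lambda(x,dy).$$
By stationarity and duality,
$$\mathbb E\int|y|^2K_\lambda^2(0,dy)=2\mathbb E\omega+2\mathbb E\int y\cdot\chi(y)K_\lambda(0,dy)=2\mathbb E\omega-2\mathbb E[\chi(k)\cdot\chi(-k)].$$
The resolvent identity gives $\partial_\lambda(\lambda K_\lambda)=2K_\lambda-K_\lambda^2$, and the first claim follows.

The second claim is the usual energy bound, as in [KO02, TV12]. We have
$$(\lambda-L)\chi=b,\qquad(\lambda-L)\omega=2d\nu+4\nu\nabla\cdot\chi+2b\cdot\chi .$$
By (2.8) and the classical Caccioppoli inequality, $\nabla\chi$ and $\nabla\omega$ have finite second moments. Write $b=\nabla\cdot k^-+b^+$, where $k^-$ is the sum of the shells with $3^n\le r=r(\lambda)$. Then $\mathbb E|k^-|^2\le C\gamma^{-1}r^{2\gamma}$ and $\mathbb E|b^+|^2\le Cr^{2\gamma-2}$.

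The divergence of an integrable stationary field has mean zero. Averaging the second equation, and testing the first with $\chi$, we find
$$d\,(s-\nu)=\mathbb E\Big[b^+\cdot\chi-\sum_{i,l}k^-_{il}\partial_i\chi_l\Big]=\lambda\mathbb E|\chi|^2+\nu\mathbb E|\nabla\chi|^2 .$$
Thus $s\ge\nu$. By the Cauchy–Schwarz inequality, $d(s-\nu)\le\lambda^{-1}\mathbb E|b^+|^2+\nu^{-1}\mathbb E|k^-|^2$. Since $\lambda r^2=s\geq\nu$, the claim follows. ∎

## 3. Quasi-local random kernels

In this section we work in any units in which (2.1) holds for some $g\le C\gamma^{1/2}$.

### 3.1. Definition and elementary properties

**Definition 3.1.** We write $A\in\mathcal O_r^j(M)$ if, for every $N$ and every $\rho r$-coupling with $\rho\ge1$,
$$[A]_{r,N}=O_p(M\varepsilon^j),\qquad[A-A']_{r,0}=O_p(M\varepsilon^j\rho^{-\alpha}).$$
The constants are uniform in $r,M,\nu,\gamma$. We call $A$ *balanced* if $A1=0$ and $\int Af=0$ for all bounded $f$ with compact support.

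Only finitely many orders $j$ will occur. The class is stable under sums and integrals, with the sizes $M$ adding, and it contains $\mathbb EA$ whenever it contains $A$. The kernels $G$ and $\nabla G$ belong to $\mathcal O^0_1(1)$.

**Lemma 3.2.** *Let $A\in\mathcal O^j_r(1)$.*

1. *If $B\in\mathcal O_r^i(1)$, then $AB\in\mathcal O_r^{i+j}(1)$.*
2. *If $r'\ge r$, then $A\in\mathcal O^j_{r'}((r'/r)^\eta)$.*
3. *If $A$ is balanced, then $A=A^R\cdot r\nabla=r\nabla\cdot A^L$ for vector kernels $A^R,A^L\in\mathcal O^j_r(1)$.*

*Proof.* Take $r=1$. Seen from a point of $B_{\rho/2}$, a $\rho$-coupling is a $(\rho/2)$-coupling. By the Cauchy–Schwarz inequality, $[\cdot]_N^2\le[\cdot]_0[\cdot]_{2N}$. Hence $[A-A']_N(z)=O_p(\varepsilon^j(\langle z\rangle/\rho)^{\alpha/2})$ for every $z$. With (1.5), and a smaller $\alpha$, this gives
$$[A]_N^*=O_p(\varepsilon^j),\qquad[A-A']_N^*=O_p(\varepsilon^j\rho^{-\alpha}).\tag{3.1}$$

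Part 1 follows from (3.1), the bound $[AB]_N\le C[A]_{N+1}[B]_N^*$, and the identity $AB-A'B'=(A-A')B+A'(B-B')$. Part 2 follows by covering $B_{r'}$ with unit balls and using (1.5).

For part 3, the condition $A1=0$ allows us to take
$$A^Rf(x)=\int A(x,dy)\,(y-x)\int_0^1f\big(x+\theta(y-x)\big)\,d\theta .$$
Next let $\phi$ be a smooth probability density supported in $B_1$. Then $\delta_0-\phi=\nabla\cdot\Psi$ for the finite vector measure $\Psi=\int\phi(h)\,h\int_0^1\delta_{\theta h}\,d\theta\,dh$. Since $A$ is balanced,
$$\phi*Af(x)=\iint\big(\phi(x-z)-\phi(x-y)\big)f(y)\,A(z,dy)\,dz .$$
We may therefore take
$$A^Lf(x)=\Psi*Af(x)+\iint(y-z)\int_0^1\phi\big(x-z-\theta(y-z)\big)d\theta\,f(y)\,A(z,dy)\,dz .$$
The last integrand vanishes unless $|x-z|,|x-y|\le1+|y-z|$. Thus $[A^R]_N+[A^L]_N\le C[A]^*_{N+d+3}$. Both formulas are linear in $A$, so (3.1) completes the proof. ∎

### 3.2. Averaging of small scales

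**Proposition 3.3.** *Let $j\geq1$ and $r\le1$. Let $A\in\mathcal O_r^j(1)$ be matrix-valued and put $\bar A=\mathbb E[A1(0)]$. Then*
$$G\nabla\cdot(A-\bar A)\nabla G\in\mathcal O_1^j(r^\alpha).$$

*Proof.* We argue entry by entry. Let $Y(x)=A1(x)-\bar A$.

*Step 1.* We show that, for some $\delta\asymp r^{1/4}$, the average $Y_\delta(x)$ of $Y$ over $x+[0,\delta]^d$ satisfies
$$Y_\delta(x)=O_p(\varepsilon^jr^\alpha).\tag{3.2}$$
Let $\hat Y(x)$ be the conditional expectation of $Y(x)$ given the restrictions to $B_{r^{1/2}}(x)$ of the shells with $\ell_n\le r^{1/2}$. Two conditionally independent environments form an $r^{1/2}$-coupling around $x$. Hence $Y-\hat Y=O_p(\varepsilon^jr^{\alpha/2})$.

Let $h=(3+\sqrt d)r^{1/2}$ and $\delta=h\lceil r^{-1/4}\rceil$. By (J1), the values of $\hat Y$ on a translate of $h\mathbb Z^d$ are independent, identically distributed and centered. So $\hat Y_\delta$ is an average of empirical means of $n=\lceil r^{-1/4}\rceil^d$ such variables. By symmetrization and Latała's inequality [Lat97, Corollary 2], for $p\geq 2$,
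$$\Big\|\frac1n\sum_{i=1}^n\hat Y_i\Big\|_p\le C\sup\Big\{\frac p{nq}\Big(\frac np\Big)^{1/q}\|\hat Y_1\|_q:\ \max(2,p/n)\le q\le p\Big\}.$$
In this range, $\frac p{nq}(\frac np)^{1/q}\le(\frac p{nq})^{1/2}$ and $\|\hat Y_1\|_q\le C(q\gamma)^{j/2}\le C\varepsilon^j(q/p)^{1/2}$. The right side is thus at most $C\varepsilon^jn^{-1/2}$. This proves (3.2).

*Step 2.* Let $|f|_N\le1$ and $v=\partial_iGf$, so that $|v|_{1/2,N}\le C$. By (1.5),
$$\mathcal Y:=|\bar A|+\sup_z\langle z\rangle^{-1}[A]_{r,N+1}(z)=O_p(\varepsilon^jr^{-\eta}).$$
Write
$$(A-\bar A)v=\big(Av-(A1)v\big)+(Y-Y_\delta)v+Y_\delta v .$$
We apply $\partial_lG$ and evaluate at $x\in B_1$.

The first term contributes at most $C\mathcal Yr^{1/2}$, by the Hölder continuity of $v$. In the second, we move the averaging onto the function $y\mapsto\partial_lG(x-y)v(y)$. This function has modulus of continuity $C|h|^{1/2}$ in weighted $L^1$, so the contribution is at most $C\mathcal Y\delta^{1/2}$. By Hölder's inequality, the third contributes at most $C(\int e^{-|y|}|Y_\delta|^{2d})^{1/(2d)}$, which is $O_p(\varepsilon^jr^\alpha)$ by (3.2). These bounds do not depend on $f$ or $x$. For small $\eta$ they give the first estimate in Definition 3.1.

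*Step 3.* By Lemma 3.2, the kernel also lies in $\mathcal O_1^j(r^{-\eta})$. Its variation under a $\rho$-coupling is therefore $O_p(\varepsilon^j\min(r^\alpha,r^{-\eta}\rho^{-\alpha}))$. Taking the geometric mean gives the second estimate. ∎

**Corollary 3.4.** *Let $r\le1$ and $U=r^2+(1-r^2)G$. Let $E\in\mathcal O^i_r(1)$ and $F\in\mathcal O^j_r(1)$ be balanced, with $i+j\geq1$. There is a deterministic symmetric matrix $\Sigma$ such that*
$$UEFU-G\nabla\cdot\Sigma\nabla G\in\mathcal O_1^{i+j}(r^{2+\alpha}).$$
*In particular, $UEFU-\mathbb E[UEFU]\in\mathcal O_1^{i+j}(r^{2+\alpha})$.*

*Proof.* By Lemma 3.2,
$$UEFU=r^4EF+r^3(1-r^2)\big(EF^R\cdot\nabla G+G\nabla\cdot E^LF\big)+r^2(1-r^2)^2\,G\nabla\cdot(E^L\otimes F^R)\nabla G .$$
The first two terms lie in $\mathcal O_1^{i+j}(r^{3-\eta})$. Apply Proposition 3.3 to the last one. The antisymmetric part of a constant matrix does not contribute. ∎

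**Lemma 3.5.** *The kernel $GVG$ is balanced, has mean zero and lies in $\mathcal O_1^1(g\gamma^{-1/2})$. Moreover,*
$$\sup_{|f|_N\le1}\|GVGf\|_{C^{1/8}(B_1)}=O_p(\varepsilon).\tag{3.3}$$

*Proof.* We sum the kernels $G\nabla\cdot j_n\nabla G$, each of which is balanced and has mean zero.

If $\ell_n\le1$, multiplication by $j_n$ lies in $\mathcal O^1_{\ell_n}(g\gamma^{-1/2})$. By Proposition 3.3, the $n$th term lies in $\mathcal O_1^1(g\gamma^{-1/2}\ell_n^\alpha)$. Its norm into $C^{1/2}(B_1)$ is at most $C|j_n|_1=O_p(\varepsilon\ell_n^{-\eta})$. By interpolation, the norms into $C^{1/8}(B_1)$ are summable.

If $\ell_n>1$, write the term as $G\,b_n\cdot\nabla G$. Both norms are at most $C|b_n|_1=O_p(p^{1/2}g\ell_n^{\gamma-1})$. Under a $\rho$-coupling, the terms with $\ell_n>\rho$ contribute $O_p(p^{1/2}g\rho^{\gamma-1})$ in total. In the others, $b_n$ changes only outside $B_\rho$, and we gain a factor $e^{-\rho/4}$. ∎

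## 4. The flow of the resolvent

Fix $\lambda>0$ and work in the natural units at $\lambda$. For $\mu\ge1$, let $r_\mu=\mu^{-1/2}$ and
$$G_\mu=(1-\Delta/\mu)^{-1},\qquad E_\mu=K_\mu-G_\mu,\qquad F_\mu=\mu^{-1}G_\mu VG_\mu,$$
$$U_\mu=(1-\Delta/\mu)G=r_\mu^2+(1-r_\mu^2)G .$$
The kernels $E_\mu$ and $F_\mu$ are balanced. Dividing lengths by $r_\mu$ and times by $r_\mu^2$ preserves (2.1) and turns $F_\mu$ into $GVG$. Hence
$$F_\mu\in\mathcal O^1_{r_\mu}(g\gamma^{-1/2}).\tag{4.1}$$

### 4.1. An exact identity

**Lemma 4.1.** *When tested against pairs of functions in $C_c^\infty$,*
$$E_1=F_1+(\nu-1)G\Delta G+\lim_{M\to\infty}\int_1^MU_\mu E_\mu^2U_\mu\,d\mu .\tag{4.2}$$

*Proof.* Let $\mathcal R=(\mu-L)^{-1}$, $\mathcal R_0=(\mu-\Delta)^{-1}$ and $\mathcal U=(\mu-\Delta)G$. Put $T_\mu=\mathcal U(\mathcal R-\mathcal R_0)\mathcal U$, so that $T_1=E_1$. We have $\partial_\mu\mathcal U=\mathcal U\mathcal R_0=\mathcal R_0\mathcal U$. Therefore
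$$\partial_\mu T_\mu=\mathcal U\big[\mathcal R_0(\mathcal R-\mathcal R_0)+(\mathcal R-\mathcal R_0)\mathcal R_0-\mathcal R^2+\mathcal R_0^2\big]\mathcal U=-\mathcal U(\mathcal R-\mathcal R_0)^2\mathcal U .$$
The right side equals $-U_\mu E_\mu^2U_\mu$. It remains to find the limit of $T_\mu$.

Let $v=Gf$ and $w=G\tilde f$ with $f,\tilde f\in C_c^\infty$. Fix a representative $a$ of $\nu I+k$, which has polynomial growth. The function $u_\mu=(\mathcal R-\mathcal R_0)\mathcal Uf$ solves
$$(\mu-L)u_\mu=\nabla\cdot(a-I)\nabla v .$$
By (2.8) it decays at a high polynomial rate. We may thus test with $u_\mu$ to get
$$\mu\|u_\mu\|_{L^2}^2+\nu\|\nabla u_\mu\|_{L^2}^2\le\|(a-I)\nabla v\|_{L^2}\|\nabla u_\mu\|_{L^2}.$$
Hence $\nabla u_\mu\rightharpoonup0$ in $L^2$ as $\mu\to\infty$. Testing with $w$ gives
$$\int\tilde f\,T_\mu f=\int u_\mu(\mu-\Delta)w=-\int\nabla w\cdot(a-I)(\nabla v+\nabla u_\mu).$$
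This converges to $\int\tilde f\,G(L-\Delta)Gf$. ∎

### 4.2. Doubling the order of the error

**Lemma 4.2.** *Let $j\in\{\frac12,1\}$. Suppose that $E_1\in\mathcal O^j_1(1)$ in the natural units at every $\lambda$. Then, at every $\lambda$ and for all $\mu\ge1$,*
$$E_\mu\in\mathcal O^j_{r_\mu}(\mu^\eta),\qquad E_\mu-F_\mu\in\mathcal O^{2j}_{r_\mu}(\mu^\eta).\tag{4.3}$$

*Proof. Step 1.* In natural units $|\chi|\le[E_1]_1$. By (2.10),
$$|\lambda s'(\lambda)/s(\lambda)|\le C\gamma^j\quad\text{for every }\lambda .\tag{4.4}$$
In our fixed units it follows that $|\log s(\mu)|\le C\gamma^j\log\mu$. Let $\tilde G_\mu=(1-s(\mu)\Delta/\mu)^{-1}$. Then
$$\tilde G_\mu=G_\mu(1+W_\mu),\qquad W_\mu=(s(\mu)^{-1}-1)(1-\tilde G_\mu)\in\mathcal O^{2j}_{r_\mu}(\mu^\eta).$$
The hypothesis at $\mu$ says that $K_\mu-\tilde G_\mu\in\mathcal O^j_{r(\mu)}(1)$. The ratio $r(\mu)/r_\mu$ lies between $\mu^{-C\gamma^j}$ and $\mu^{C\gamma^j}$. Changing from one scale to the other costs a fixed power of this ratio, which is at most $\mu^\eta$. This proves the first claim.

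*Step 2.* We prove the second claim for $\mu=1$. By Corollary 3.4, with $\eta$ small,
$$U_\mu E_\mu^2U_\mu-G\nabla\cdot\Sigma_\mu\nabla G\in\mathcal O_1^{2j}(\mu^{-1-\alpha})$$
for deterministic symmetric matrices $\Sigma_\mu$. These remainders are integrable in $\mu$. By (4.2), the matrices $(\nu-1)I+\int_1^M\Sigma_\mu\,d\mu$ must converge to some $\Sigma$, and
$$E_1-F_1-G\nabla\cdot\Sigma\nabla G\in\mathcal O^{2j}_1(1).$$
Apply this kernel to $y_iy_l$, evaluate at the origin and take the expectation. The term $E_1$ gives zero by the choice of natural units, and $F_1$ has mean zero. The third term gives $-2\Sigma_{il}$. Hence $|\Sigma|\le C\gamma^j$, and $E_1-F_1\in\mathcal O^{2j}_1(1)$.

*Step 3.* Applied in the natural units at $\mu$, Step 2 says that
$$K_\mu-\tilde G_\mu-(1+W_\mu)F_\mu(1+W_\mu)\in\mathcal O^{2j}_{r(\mu)}(1).$$
The bounds on $W_\mu$ and $F_\mu$ give the second claim for every $\mu$. ∎

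**Proposition 4.3 (Second-order expansion).** *The estimates (4.3) and (4.4) hold with $j=1$. Moreover,*
$$E_1-\mathbb EE_1-F_1-\mathsf S\in\mathcal O_1^3(1),\tag{4.5}$$
*where*
$$\mathsf S:=\int_1^\infty\big(U_\mu F_\mu^2U_\mu-\mathbb E[U_\mu F_\mu^2U_\mu]\big)d\mu\in\mathcal O_1^2(g^2/\gamma).$$

*Proof.* Since $\min(\varepsilon^{3/4},\rho^{-1/4})\le\varepsilon^{1/2}\rho^{-1/12}$, (2.9) gives $E_1\in\mathcal O_1^{1/2}(1)$. Lemma 4.2 and (4.1) then give $E_1\in\mathcal O_1^1(1)$. We may thus apply the lemma again with $j=1$.

In Step 2 of its proof, each $U_\mu E_\mu^2U_\mu$ was shown to be a deterministic kernel plus an integrable remainder. We can therefore center (4.2):
$$E_1-\mathbb EE_1=F_1+\int_1^\infty\big(U_\mu E_\mu^2U_\mu-\mathbb E[U_\mu E_\mu^2U_\mu]\big)d\mu .$$
Write $E_\mu^2-F_\mu^2=(E_\mu-F_\mu)E_\mu+F_\mu(E_\mu-F_\mu)$. Corollary 3.4, together with (4.1) and (4.3), gives both assertions. ∎

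### 4.3. The running diffusivity

**Proposition 4.4.** *In the original units, for all $\lambda,t>0$,*
$$\Big|\frac{s(\lambda)}{\nu_{\rm eff}(r(\lambda))}-1\Big|\le C\gamma,\qquad\Big|\frac{r(1/t)}{R(t)}-1\Big|\le C\gamma .$$

*Proof. Step 1. Parity.* In natural units, apply (4.5) to the coordinate functions. Since $\mathbb E\chi=0$, we obtain $\chi=\chi_1+\chi_2+\chi_3$ with
$$\chi_1=Gb(0),\qquad\|\chi_1\|_2\le Cg,\qquad\|\chi_2\|_2\le Cg^2,\qquad\|\chi_3\|_2\le C\gamma^{3/2}.$$
Here $\chi_1$ is odd in $k$ and $\chi_2$ is even. Their cross terms cancel in $\chi(k)\cdot\chi(-k)$. Using (2.10) and $g^4\le Cg\gamma^{3/2}$, we get
$$\frac{\lambda s'(\lambda)}{s(\lambda)}=-\frac1d\,\mathbb E|\chi_1|^2+O(g\gamma^{3/2}+\gamma^3).\tag{4.6}$$

*Step 2. The leading term.* Return to the original units, and write $r=r(\lambda)$ and $s=s(\lambda)$. Let $\mathfrak m(d\xi)$ be $|\xi|^{-2}$ times the trace of the spectral measure of $b_0$. By (J4), its mass is $dc_*\log3$. It is dominated by the spectral measure of $j_0$, so it has a bounded density by (J1) and (J2). Also $\int|\xi|^2d\mathfrak m=\mathbb E|b_0(0)|^2\le C$. Define
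$$\Phi(r)=\frac2d\sum_{n\in\mathbb Z}9^{\gamma n}\int\frac{z_n}{1+z_n}\,d\mathfrak m,\qquad z_n=9^{-n}r^2|\xi|^2 .$$
By independence and scaling, the dimensionless quantity in (4.6) is
$$\frac1d\,\mathbb E|\chi_1|^2=\frac1{d\,s^2}\sum_n9^{\gamma n}\int\frac{z_n}{(1+z_n)^2}\,d\mathfrak m=\frac{r\Phi'(r)}{4s^2}.$$
Comparing $z_n/(1+z_n)$ with the indicator of $\{z_n\ge1\}$, we find
$$\sum_n9^{\gamma n}\frac{z_n}{1+z_n}=(r|\xi|)^{2\gamma}\Big(\frac1{2\gamma\log3}+O(1)\Big).$$
The properties of $\mathfrak m$ give $\int|\xi|^{2\gamma}d\mathfrak m=dc_*\log3+O(\gamma)$. Hence $\Phi(r)=c_*\gamma^{-1}r^{2\gamma}(1+O(\gamma))$.

*Step 3. Integration.* By (4.4), $d\log r/d\log\lambda=-\frac12+O(\gamma)$. We may therefore regard $s$ as a function of $r\in(0,\infty)$. Since $r\Phi'\le Cg^2s^2$, (4.6) becomes
$$\Big|r\frac d{dr}\big(s^2-\Phi\big)\Big|\le C\gamma^{3/2}r^\gamma\nu_{\rm eff}(r)+C\gamma^3\nu_{\rm eff}(r)^2 .\tag{4.7}$$
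Let $r_0=(\gamma\nu)^{1/\gamma}$. For $r\le r_0$, (2.10) shows that $s^2-\nu^2$, $\Phi$ and $\nu_{\rm eff}^2-\nu^2$ are all $O(\gamma\nu^2)$. This proves the first claim in that range.

For $r>r_0$, integrate (4.7) from $r_0$. The accumulated error is at most
$$C\gamma^{1/2}r^\gamma\nu_{\rm eff}(r)+C\gamma^3\nu^2\log(r/r_0)+C\gamma r^{2\gamma}.$$
We have $2\gamma\log(r/r_0)\le(r/r_0)^{2\gamma}=r^{2\gamma}/(\gamma\nu)^2$ and $r^{2\gamma}\le C\gamma\nu_{\rm eff}(r)^2$. The error is thus at most $C\gamma\nu_{\rm eff}(r)^2$, and the first claim follows.

*Step 4. The length scale.* For $r=r(1/t)$ we have shown that $r^4=t^2\nu_{\rm eff}(r)^2(1+O(\gamma))$. For $R=R(t)$, put $x=R^2/(\nu t)\ge1$. The definition of $R$ gives
$$R^4-t^2\nu_{\rm eff}(R)^2=x^{-2}(x^\gamma-1)R^4\in[0,\gamma R^4].$$
The derivative of $\log(r^4/\nu_{\rm eff}(r)^2)$ with respect to $\log r$ is at least $3$. Hence $r/R=1+O(\gamma)$. ∎

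## 5. The displacement of the particle

Fix $t>0$ and set $r_t=r(1/t)$. We work in the natural units at $\lambda=1/t$, in which the time $t$ becomes $1$. Let $P_\tau$ be the semigroup of $L$ and $Q_\tau=e^{\tau\Delta}$. Define
$$P_\tau^{(1)}f(0)=\int_0^\tau Q_\sigma VQ_{\tau-\sigma}f(0)\,d\sigma=-\int_0^\tau\!\!\int\nabla q_\sigma\cdot(k-k(0))\nabla Q_{\tau-\sigma}f\,dx\,d\sigma .$$
The last integral converges absolutely, and it is continuous in $f$ for the norm $|\cdot|_N$.

### 5.1. From the resolvent to fixed times: the proofs of Theorems A and C

**Proposition 5.1.** *For each $\beta\in(0,1)$ and $N$, there are random variables $\Theta_1=O_p(\varepsilon)$ and $\Theta_2=O_p(\varepsilon^2)$ such that, for all $\tau\le1$ and all $f$,*
$$|(P_\tau-Q_\tau)f(0)|\le\Theta_1|f|_{\beta,N},\qquad|(P_\tau-Q_\tau-P_\tau^{(1)})f(0)|\le\Theta_2|f|_{\beta,N}.\tag{5.1}$$

*Proof.* We may assume that $\beta\le\frac18$.

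*Step 1.* Let $f$ be smooth, with derivatives of polynomial growth. Let $\mu\ge1$ and $h_\sigma=(1-\Delta/\mu)Q_\sigma f$. For a kernel $A$ and $\Pi\in\{P,Q\}$, set
$$\mathcal T_\mu(\Pi,A)f=Ah_\tau(0)-\Pi_\tau Ah_0(0)+\int_0^\tau\Pi_\sigma A(\mu-\Delta)h_{\tau-\sigma}(0)\,d\sigma .$$
We claim that
$$(P_\tau-Q_\tau)f(0)=\mathcal T_\mu(P,E_\mu)f,\qquad P^{(1)}_\tau f(0)=\mathcal T_\mu(Q,F_\mu)f .\tag{5.2}$$
Let $w_\sigma=K_\mu h_{\tau-\sigma}=Q_{\tau-\sigma}f+E_\mu h_{\tau-\sigma}$. From $Lw_\sigma=\mu(w_\sigma-h_{\tau-\sigma})$ we get
$$(\partial_\sigma+L)w_\sigma=E_\mu(\mu-\Delta)h_{\tau-\sigma}.$$
Integrating the derivative of $P_\sigma w_\sigma(0)$ gives the first identity.

For the second, let $z_\sigma=F_\mu h_{\tau-\sigma}=(\mu-\Delta)^{-1}VQ_{\tau-\sigma}f$. The first two terms of $\mathcal T_\mu(Q,F_\mu)f$ sum to $-\int_0^\tau Q_\sigma(\partial_\sigma+\Delta)z_\sigma(0)\,d\sigma$. The third equals $\int_0^\tau Q_\sigma(\mu+\partial_\sigma)z_\sigma(0)\,d\sigma$. Their sum is $P_\tau^{(1)}f(0)$.

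*Step 2.* Let $|f|_{\beta,N}\le1$, and let $f=\sum_{i\ge0}f_i$ be its Littlewood–Paley decomposition. We apply (5.2) to $f_i$ with $\mu=4^i$. Each function $(1-\Delta/\mu)^lQ_\sigma f_i$ is the convolution of $f$ with a Schwartz kernel at scale $2^{-i}$, and this kernel has integral zero if $i\ge1$. For $l=1,2$ and $\sigma\le1$, its norm $|\cdot|_N$ is thus at most $C2^{-i\beta}e^{-c\mu\sigma}$. Hence
$$|h_0|_N+|h_\tau|_N+\int_0^\tau|(\mu-\Delta)h_\sigma|_N\,d\sigma\le C2^{-i\beta}.\tag{5.3}$$
By (2.2),
$$|\mathcal T_\mu(P,A)f_i|\le C2^{-i\beta}[A]_N^*\sup_{\sigma\le1}\mathbf E^0\langle X_\sigma\rangle^{N+1}.\tag{5.4}$$
Proposition 4.3 and Lemma 3.2 give
$$[E_\mu]_N^*=O_p(\varepsilon\mu^\eta),\qquad[E_\mu-F_\mu]_N^*=O_p(\varepsilon^2\mu^\eta).$$
Take $A=E_\mu$ in (5.4), use (2.8) and sum over $i$. This proves the first estimate.

*Step 3.* By (5.2), the remainder in the second estimate, for $f_i$, equals
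$$\mathcal T_\mu(P,E_\mu-F_\mu)f_i+\big(\mathcal T_\mu(P,F_\mu)-\mathcal T_\mu(Q,F_\mu)\big)f_i .$$
By (5.4), the first terms sum to $O_p(\varepsilon^2)$, uniformly in $f$ and $\tau$.

Let $\mathcal Z_\mu$ be the norm of $F_\mu$ from $|\cdot|_N$ to $|\cdot|_{\beta/2,N+1}$. Rescaling (3.3) and using (1.5), we get $\mathcal Z_\mu=O_p(\varepsilon\mu^{\beta/4+\eta})$. Let $\tilde\Theta_1$ be the variable in the first estimate with exponents $(\beta/2,N+1)$. By (5.3), the second term is at most $C2^{-i\beta}\tilde\Theta_1\mathcal Z_\mu$. Since $\mu^{\beta/4}=2^{i\beta/2}$, these terms also sum to $O_p(\varepsilon^2)$. ∎

*Proof of Theorem C.* In the original units, $P_1^{(1)}f(0)$ is the functional $\mathcal L_t(f)$ of (1.4). The theorem follows from Propositions 4.4 and 5.1, since $|\mathcal L_t(f)|\le(\Theta_1+\Theta_2)|f|_{\beta,N}$. ∎

*Proof of Theorem A.* For $f(x)=|x|^2$, the integrand of (1.4) is a multiple of $x\cdot(k(r_tx)-k(0))x$, which is zero. Theorem C gives
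$$\mathbf E^0|X_t|^2-2dr_t^2=O_p(p\gamma\,r_t^2).$$
For $f(x)=x_i$ it gives $\mathbf E^0X_t=O_p((p\gamma)^{1/2}r_t)$. We use this with $2p$ in place of $p$, and conclude by $r_t=R(t)(1+O(\gamma))$. ∎

### 5.2. The quadratic fluctuation: the proof of Theorem B

We keep the natural units and write $\mathsf M=\mathbf E^0|X_1|^2$. If $t\ge t_*$ then, in the original units, $\nu^2\le c_*\gamma^{-1}R(t)^{2\gamma}$. Hence $g\ge c\gamma^{1/2}$.

*Step 1. Expansion to second order.* Define the functionals
$$\Lambda f=\int_0^1P_\sigma f(0)\,d\sigma-P_1f(0),$$
and define $\Lambda_0$ and $\Lambda_1$ in the same way from $Q$ and $P^{(1)}$. Let $\psi,\psi_1,\psi_2$ be the images of $|y|^2$ under $E_1,F_1,\mathsf S$. These kernels annihilate constants. Thus (5.2), with $\mu=\tau=1$, gives
$$\mathsf M-2d=\psi(0)+\Lambda\psi,\qquad\psi_1(0)+\Lambda_0\psi_1=P_1^{(1)}|y|^2(0)=0 .$$
By the choice of units, $\mathbb E\psi=0$. By (4.5) and (2.2),
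$$|\psi-\psi_1-\psi_2|_4=O_p(\varepsilon^3),\qquad|\psi-\psi_1|_4=O_p(\varepsilon^2).$$
By (3.3) and (2.9), $|\psi_1|_{1/8,4}=O_p(\varepsilon)$ and $|\psi|_{1/8,4}=O_p(1)$. Interpolation yields $|\psi-\psi_1|_{1/32,4}=O_p(\varepsilon^{3/2})$.

The estimates (5.1) hold simultaneously for all $f$, so they apply to these random functions. They give $(\Lambda-\Lambda_0)(\psi-\psi_1)=O_p(\varepsilon^{5/2})$ and $(\Lambda-\Lambda_0-\Lambda_1)\psi_1=O_p(\varepsilon^3)$. Therefore
$$\mathsf M=2d+\psi_2(0)+\Lambda_0\psi_2+\Lambda_1\psi_1+O_p(\varepsilon^{5/2}).\tag{5.5}$$

*Step 2. Two large shells.* Choose two consecutive shells, of scales $\ell$ and $3\ell$, with $\ell\geq1$ to be fixed. Let $v_1,v_2$ be their drifts and $V_i=v_i\cdot\nabla$. By independence and (J3), the law of the environment is invariant under a change of sign of either shell. Let $\pi$ be the projection onto random variables which are odd under both changes. It is a contraction in $L^p$ and annihilates constants, so
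$$\|\mathsf M-a\|_p\ge\|\pi\mathsf M\|_p\qquad\text{for all }a\in\mathbb R .\tag{5.6}$$
Since $U_\mu G_\mu=G$ and $\int_1^\infty(\mu-\Delta)^{-2}d\mu=G$,
$$\pi\mathsf S=GV_1GV_2G+GV_2GV_1G .$$
Thus (5.5) gives $\pi\mathsf M=\Gamma(v_1,v_2)+\Gamma(v_2,v_1)+O_p(\varepsilon^{5/2})$, where
$$\Gamma(v_1,v_2)=GV_1w(0)+\Lambda_0GV_1w+\Lambda_1^{v_1}w,\qquad w=G(2v_2\cdot y).$$
Here $\Lambda_1^{v_1}$ denotes $\Lambda_1$ with $V$ replaced by $V_1$.

The form $\Gamma$ is bilinear, and $|\Gamma(v_1,v_2)|\le C|v_1|_2|v_2|_2$. For constant fields we have $w=2v_2\cdot y$, and its three terms equal $2v_1\cdot v_2$, $0$ and $-v_1\cdot v_2$. By (2.1) and (1.5),
$$|v_i|_2=O_p(\varepsilon\ell^{\gamma-1}),\qquad|v_i-v_i(0)|_2=O_p(\varepsilon\ell^{\gamma-2}).$$
Consequently, with constants independent of $\ell$,
$$\pi\mathsf M=2v_1(0)\cdot v_2(0)+O_p\big(\varepsilon^2\ell^{2\gamma-3}+\varepsilon^{5/2}\big).\tag{5.7}$$

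*Step 3. Conclusion.* The measure $\mathfrak m$ has mass $dc_*\log3$ and a bounded density, so $\int|\xi|^2d\mathfrak m\ge c$. By (J3) and $g\ge c\gamma^{1/2}$, the independent centered vectors $v_i(0)$ have scalar covariances of size at least $c\gamma\ell^{2\gamma-2}$. Their $L^4$ norms are at most $C\gamma^{1/2}\ell^{\gamma-1}$. Interpolating $L^2$ between $L^1$ and $L^4$, we obtain for $p=1$
$$\|v_1(0)\cdot v_2(0)\|_p\ge c\varepsilon^2\ell^{2\gamma-2},\qquad\|v_1(0)\|_{2p}\ge c\varepsilon\ell^{\gamma-1}.\tag{5.8}$$
For Gaussian shells, (5.8) holds for every $p\geq1$.

First fix $\ell$ comparable to a large constant, and then require $p\gamma$ to be small. By (5.6), (5.7) and (5.8), $\|\mathsf M-a\|_p\ge cp\gamma$ for every $a$. This is the first bound in (1.3).

Finally, apply (5.1) to the coordinate functions. The part of $\mathbf E^0X_1$ which is odd in the first of the two shells equals
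$$\int_0^1Q_\sigma v_1(0)\,d\sigma+O_p(\varepsilon^2)=v_1(0)+O_p\big(\varepsilon\ell^{\gamma-2}+\varepsilon^2\big).$$
The same choices and (5.8) give $\|\mathbf E^0X_1\|_{2p}\ge c(p\gamma)^{1/2}$. This is the second bound in (1.3). ∎

## References

[ABK24] S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

[ABK26] S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.

[AZ26] S. Armstrong and S. Zahedi. Anomalous scaling of structure functions in self-similar random incompressible flows. arXiv:2612.50939.

[BG90] J.-P. Bouchaud and A. Georges. Anomalous diffusion in disordered media: statistical mechanisms, models and physical applications. *Phys. Rep.* 195 (1990).

[BK91] J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. *Comm. Math. Phys.* 142 (1991).

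[CHT22] G. Cannizzaro, L. Haunschmid-Sibitz and F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. *Ann. Probab.* 50 (2022).

[CMOW22] G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.

[Duc21] P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

[ES13] W. E and H. Shen. Exact renormalization group analysis of turbulent transport by the shear flow. arXiv:1307.6000.

[HK88] J. Honkonen and E. Karjalainen. Diffusion in a random medium with long-range correlations. *J. Phys. A* 21 (1988).

[KO02] T. Komorowski and S. Olla. On the superdiffusive behavior of passive tracer with a Gaussian drift. *J. Stat. Phys.* 108 (2002).

[Lat97] R. Latała. Estimation of moments of sums of independent real random variables. *Ann. Probab.* 25 (1997), 1502–1513.

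[Paz83] A. Pazy. *Semigroups of Linear Operators and Applications to Partial Differential Equations.* Springer, 1983.

[Pol84] J. Polchinski. Renormalization and effective Lagrangians. *Nuclear Phys. B* 231 (1984).

[TV12] B. Tóth and B. Valkó. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. *J. Stat. Phys.* 147 (2012).
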